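\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lap}{\boldsymbol{\mathcal{L}}}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\core}{core}

\title{Relative Error Approximation of All Laplacian Eigenvalues\\ in Nearly Linear and Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that approximates \emph{every} eigenvalue of the Laplacian of a weighted graph with $n$ vertices and $m$ edges to within an absolute constant factor in $\tilde O(m+n)$ time. A second algorithm achieves a factor $1\pm\epsilon$, for any fixed $\epsilon$, in $\tilde O(m+n^{2-\Omega(\epsilon)})$ time. To our knowledge, no subquadratic algorithm was known for either guarantee. Random sampling makes both algorithms sublinear: with degree and neighbor queries, all eigenvalues of the normalized Laplacian of a connected graph can be approximated to a constant factor in $\tilde O(n/\lambda_2)$ time. This answers, for graphs, a question of Bhattacharjee, Dexter, Drineas, Musco, and Ray, who obtained additive error in sublinear time and asked when relative error is possible. The main difficulty is that eigenvalues must be counted exactly across a spectral gap. We show that a gap of constant ratio always comes from disjoint clusters, which can be found and removed quickly. As a consequence, if $\lambda_{k+1}/\lambda_k$ exceeds an absolute constant, then the graph has $k$ disjoint sets of conductance $O(\sqrt{\lambda_k})$. This is a higher-order Cheeger inequality in which neither the hypothesis nor the conclusion has a factor depending on $k$.
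\end{abstract}

\section{Introduction}

The eigenvalues of a graph Laplacian describe how fast random walks mix and how many well separated pieces the graph has at each scale. A full eigendecomposition takes matrix multiplication time. Laplacian solvers give relative error approximations to the first few eigenvalues in nearly linear time \cite{ST14,KLP16}. For the whole spectrum, one can sparsify the graph and count the eigenvalues below each threshold by computing a trace with $n$ solves. This takes $\tilde O(n^2)$ time, even if the graph has only $O(n)$ edges.

Bhattacharjee, Dexter, Drineas, Musco, and Ray \cite{BDDMR} showed that sampling approximates all eigenvalues of a symmetric matrix $\bv A$ in sublinear time. The error is additive: $\epsilon n$ or $\epsilon\sqrt{\nnz(\bv A)}$ for bounded entries, and $\epsilon\norm{\bv A}_F$ in general. Their sample bounds have since been made essentially tight \cite{SW25,MWW26}. For a sparse graph, however, these errors typically exceed every eigenvalue. The authors of \cite{BDDMR} show that relative error is out of reach in their model, and close by asking which assumptions on the matrix or on the access to it would allow it. We take up this question for graphs.

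\begin{center}
\emph{Can all eigenvalues of a graph Laplacian be approximated to relative error\\ in less than quadratic time, or even without reading the whole graph?}
\end{center}

The obstacle is already present in a graph made of $k$ weakly connected expanders. There $\lambda_k\ll\lambda_{k+1}$, so approximating both requires knowing $k$ \emph{exactly}. One sample of a stochastic trace estimator gives $k\pm\sqrt k$, and about $k$ samples are needed to remove the error. The rank estimation lower bound of \cite{SW23} indicates that this cost is inherent for methods that see only matrix-vector products. A faster algorithm has to use the graph.

\subsection{Our Contributions}

Let $G$ be an undirected weighted graph with $n$ vertices, $m$ edges, and Laplacian $\bv L$. Let $\pi_1,\dots,\pi_n$ be positive vertex weights and $\bv\Pi=\mathrm{diag}(\pi)$. We write $0=\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of
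\[
\Lap=\bv\Pi^{-1/2}\bv L\bv\Pi^{-1/2}.
\]
Unit weights give the combinatorial Laplacian, and weighted degrees give the normalized Laplacian. In algorithmic statements, weights and accuracy parameters lie in $[n^{-O(1)},n^{O(1)}]$. Running times are expected numbers of arithmetic operations, $\tilde O$ hides powers of $\log n$, and the output is correct with high probability. Our main result is the following.

\begin{theorem}[Nearly Linear Time Eigenvalue Approximation]\label{thm:main}
There are an absolute constant $\kappa$ and an algorithm that, given $G$ and $\pi$, runs in time $\tilde O(m+n)$ and returns $\tilde\lambda_1,\dots,\tilde\lambda_n$ with
\[
\lambda_i/\kappa\le\tilde\lambda_i\le\kappa\lambda_i\qquad\text{for all }i\in[n].
\]
\end{theorem}

Nothing is assumed about the spectrum, and there is no slack in the index $i$. The constant from our proof is very large, and we have not optimized it. A different method gives arbitrary accuracy, still in subquadratic time.

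\begin{theorem}[High Accuracy in Subquadratic Time]\label{thm:eps}
There are an absolute constant $c>0$ and an algorithm that, given $G$, $\pi$, and $\epsilon\in(0,1)$, runs in time $(m+n^{2-c\epsilon})\cdot\poly(\log n,1/\epsilon)$ and returns estimates with $|\tilde\lambda_i-\lambda_i|\le\epsilon\lambda_i$ for all $i\in[n]$.
\end{theorem}

\noindent\textbf{Sublinear time via sampling.} A \emph{degree query} returns the weighted degree $d_u$ of a vertex $u$. A \emph{neighbor query} returns a random neighbor of $u$, drawn in proportion to edge weight.

\begin{theorem}[Relative Error in Sublinear Time]\label{thm:sub}
Let $\Lap$ be the normalized Laplacian of a graph without isolated vertices, accessed by degree and neighbor queries. There are absolute constants $\kappa',c>0$ such that, for $\gamma\in(0,1]$ and $\epsilon\in(0,1)$, one can compute estimates satisfying, for all $i\in[n]$,
\begin{enumerate}
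\item[(a)] $\lambda_i/\kappa'-\gamma\le\tilde\lambda_i\le\kappa'\lambda_i+\gamma$, in time $\tilde O(n/\gamma)$;
\item[(b)] $|\tilde\lambda_i-\lambda_i|\le\epsilon(\lambda_i+\gamma)$, in time $(n/\gamma+n^{2-c\epsilon})\cdot\poly(\log n,1/\epsilon)$.
\end{enumerate}
If the graph is connected, the additive terms can be removed at the cost of replacing $n/\gamma$ by $n/\lambda_2$ in the running times. The value of $\lambda_2$ need not be known.
\end{theorem}

For general symmetric matrices we obtain a finer error scale than those of \cite{BDDMR}, at a higher but still subquadratic cost. Let $|\bv A|$ be the entrywise absolute value of $\bv A$, and note that $\norm{\bv A}_2\le\norm{|\bv A|}_2\le\norm{\bv A}_F$.

\begin{theorem}[General Symmetric Matrices]\label{thm:matrix}
Let $\bv A\in\R^{n\times n}$ be symmetric. Suppose that for any row $u$ we can query $\sum_v|\bv A_{uv}|$, and can sample an index $v$ with probability proportional to $|\bv A_{uv}|$, together with the sign of $\bv A_{uv}$. Then all eigenvalues of $\bv A$ can be approximated to $\pm\epsilon\norm{|\bv A|}_2$ in time $n^{2-c\epsilon}\poly(\log n,1/\epsilon)$, for an absolute constant $c>0$.
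\end{theorem}

For a nonnegative matrix, such as an adjacency matrix, the error is $\epsilon\norm{\bv A}_2$. For a matrix with at most $d$ nonzeros per row it is at most $\epsilon\sqrt d\,\norm{\bv A}_2$.

\medskip
\noindent\textbf{A Cheeger inequality under a constant gap.} The proof of Theorem \ref{thm:main} also yields a structural result. The conductance of a set is the weight of the edges leaving it, divided by the sum of its degrees.

\begin{theorem}[Constant Gaps Come from Clusters]\label{thm:cheeger}
There is an absolute constant $\kappa''$ such that, if $\lambda_{k+1}>\kappa''\lambda_k$, then there are $k$ nonzero nonnegative vectors $\psi_1,\dots,\psi_k$ with disjoint supports and $\psi_j^T\bv L\psi_j\le\kappa''\lambda_k\,\psi_j^T\bv\Pi\psi_j$. In particular, for the normalized Laplacian there are $k$ disjoint nonempty sets of conductance $O(\sqrt{\lambda_k})$.
\end{theorem}

\noindent\textbf{Comparison to known bounds.} Without a gap, the higher-order Cheeger inequalities \cite{LOT14,LRTV12} lose a factor depending on $k$, and a loss of $\sqrt{\log k}$ is necessary. Lee, Oveis Gharan, and Trevisan \cite{LOT14} remove the loss when the gap is polylogarithmic in $k$, at the price of finding fewer sets. The structure theorems of \cite{OT14,PSZ17} produce exactly $k$ clusters with further properties, but assume a gap polynomial in $k$. Theorem \ref{thm:cheeger} produces exactly $k$ sets from a constant gap. It does not assert that the sets cover the graph.

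\subsection{Related Work}

The sampling algorithms of \cite{BDDMR,SW25,MWW26} use a number of samples that is essentially independent of $n$. This is possible because only $1/\epsilon^2$ eigenvalues can exceed $\epsilon\norm{\bv A}_F$ in magnitude. In our setting all $n$ eigenvalues matter.

Spectral density estimation bounds the \emph{average} additive error. For normalized Laplacians it can be done in $2^{O(1/\epsilon)}$ time \cite{CKSV18}, which is optimal in the exponent \cite{LLY26}, or in $n\cdot\poly(1/\epsilon)$ time \cite{BKM22,JKMSS24}. The histograms of \cite{MNSUW18} allow relative error in the number of eigenvalues per bucket. Neither guarantee controls an individual eigenvalue next to a gap. The sparsifiers of \cite{Lee13,JKMSS24} preserve all eigenvalues up to additive error and are built by sampling, but their spectra must still be computed. The sampling in Section \ref{sec:sampling} follows these works.

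Fast spectral clustering algorithms \cite{PSZ17,GKLMS21} assume that the input is clusterable, with a gap that grows with $k$. We use the spectral embedding and its isotropy as in \cite{LOT14}, and a trimming step in the style of \cite{SaW19}. Rigidity statements of a similar flavor appear in Kun's work on property (T) \cite{Kun16} and in Kitaev's work on almost idempotent channels \cite{Kit24}, although we use neither.

Theorem \ref{thm:eps} builds on probing, in which a graph coloring reduces the variance of a trace estimate \cite{TS12,FRS25}. The existing analyses use the decay of matrix functions with graph distance, and color a power of the graph. We need a version for arbitrary degrees that returns a valid integer count whether or not there is a gap.

\subsection{Technical Overview}

Fix a scale $t$. The resolvent $t(\Lap+t\bv I)^{-1}$ is entrywise nonnegative, and Schur complement sparsification gives an explicit sparse approximation $\bv M$ to it. Eigenvalues of $\Lap$ far below $t$ become eigenvalues of $\bv M$ near $1$, and those far above $t$ become eigenvalues near $0$. Let $N(x)$ count the eigenvalues of $\bv M$ that are at least $x$. For Theorem \ref{thm:main} it suffices to find an integer between $N(1-c_0)$ and $N(c_0)$, for a constant $c_0>0$.

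\medskip
\noindent\textbf{Either there is slack or there are clusters.} If these two counts differ by a constant factor, a trace estimate with constant relative error does the job. Otherwise $\bv M$ is close to a projection $\bv Y$ on most of the relevant dimensions. Write $\bv Y$ as the Gram matrix of vectors $F_u$, one per vertex. Applying a Lipschitz map to the $F_u$ increases their Dirichlet energy by at most a constant factor. So the new Gram matrix must again be supported mostly on the range of $\bv Y$. We apply this to the Gram matrix
\[
\bv K_{uv}=\frac{2\langle F_u,F_v\rangle^2}{\norm{F_u}^2+\norm{F_v}^2}.
\]
The conclusion is that a typical $F_u$ is correlated only with vectors that nearly equal it. These vectors form a cluster. All estimates are traces, so no factor depending on the number of clusters appears.

\medskip
\noindent\textbf{Removing clusters.} This argument accounts only for a constant fraction of the eigenvalues near $1$. We find the corresponding clusters by local searches from random seeds, delete them, and repeat on the remaining principal submatrix. Each deleted cluster accounts for exactly one eigenvalue. Errors do not accumulate over the rounds, because being a cluster is a property of the set itself, with fixed constants. After $O(\log n)$ rounds, either there is slack or no eigenvalue near $1$ is left.

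\medskip
\noindent\textbf{High accuracy.} A gap of ratio $1+\epsilon$ need not come from clusters. For Theorem \ref{thm:eps} we estimate a trace with $n^{1-\Omega(\epsilon)}$ probing vectors. Short random walks locate the large entries of a low degree approximation to the counting function, and a coloring removes these entries from the variance. Eigenvalues near the threshold add variance, but they also widen the range of acceptable answers, and the second effect dominates.

\subsection{Towards Optimal Running Time}

Any finite factor approximation of $\lambda_2$ decides connectivity, so Theorem \ref{thm:main} is optimal up to logarithmic factors. We do not know whether Theorem \ref{thm:eps} is close to optimal. Its saving in the exponent vanishes as $\epsilon\to0$, and we have no superlinear lower bound.

\section{Notation and Preliminaries}

``With high probability'' means with probability $1-n^{-C}$ for any desired constant $C$. For a set $S$ we write $\one_S$ for its indicator vector and $\pi(S)=\sum_{u\in S}\pi_u$. We let $\norm f_\pi^2=\sum_u\pi_uf_u^2$ and $x_+=\max(x,0)$. We use the following known facts.

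\begin{fact}[Step polynomials; see e.g.\ \cite{DGJSV10}]\label{fact:step}
There is $c_1>0$ such that for all $t\in\R$, $\beta\in(0,1]$, and integers $r\ge0$, there is an explicit polynomial $q$ of degree at most $r$ with the following properties on $[-1,1]$. It takes values in $[0,1]$, it is at most $\theta$ for $x\le t-\beta$, and it is at least $1-\theta$ for $x\ge t+\beta$, where $\theta=2e^{-c_1\beta r}$.
\end{fact}
We call $q$ a \emph{step at $t$ of width $\beta$ and error $\theta$}. One obtains it by composing a Jackson approximation of a ramp with a majority polynomial.

\begin{fact}[Schur complement sparsification \cite{DKPRS17}]\label{fact:schur}
Given a graph with $n$ vertices and $m$ edges, a set of terminals, and $\xi\in(0,1/2)$, one can compute in time $\tilde O(m+n/\xi^2)$ a Laplacian $\tilde{\bv S}$ on the terminals with $\tilde O(n/\xi^2)$ nonzeros. With high probability $(1-\xi)\bv S\preceq\tilde{\bv S}\preceq(1+\xi)\bv S$, where $\bv S$ is the Schur complement of the graph's Laplacian onto the terminals.
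\end{fact}

\begin{fact}[Concentration]\label{fact:conc}
Each of the following holds with high probability.
\begin{enumerate}
\item[(a)] \cite{AT11} The trace of a positive semidefinite $n\times n$ matrix can be estimated to relative error $\xi$ with $O(\xi^{-2}\log n)$ matrix-vector products.
\item[(b)] \cite{JL84} A scaled Gaussian map to $O(\log n)$ dimensions preserves the norms and pairwise distances of $n$ given vectors up to a factor $1\pm0.1$.
\item[(c)] \cite{Tro15} If $\bv X_j$ are independent symmetric $n\times n$ matrices with $\norm{\bv X_j}_2\le\ell$ and $\norm{\sum_j\E\bv X_j^2}_2\le\sigma^2$, then $\norm{\sum_j(\bv X_j-\E\bv X_j)}_2=O(\sigma\sqrt{\log n}+\ell\log n)$.
\end{enumerate}
\end{fact}

\begin{fact}[Pinching \cite{Bha97}]\label{fact:pinch}
If $g$ is convex and $\bv M_1,\bv M_2,\dots$ are the diagonal blocks of a symmetric matrix $\bv M$ under a partition of the indices, then $\sum_j\tr g(\bv M_j)\le\tr g(\bv M)$.
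\end{fact}

\begin{definition}[Diffusion]
A \emph{diffusion} is a pair $(\bv W,\pi)$ in which $\pi$ is positive and $\bv W$ is symmetric, positive semidefinite, and entrywise nonnegative, with $\ell_u:=\pi_u-\sum_v\bv W_{uv}\ge0$ for all $u$. Its matrix is $\bv M=\bv\Pi^{-1/2}\bv W\bv\Pi^{-1/2}$, and its energy is
\begin{equation}\label{eq:energy}
\En(f)=f^T(\bv\Pi-\bv W)f=\frac12\sum_{u,v}\bv W_{uv}(f_u-f_v)^2+\sum_u\ell_uf_u^2 .
\end{equation}
\end{definition}

We have $0\le\En(f)\le\norm f_\pi^2$, and the eigenvalues of $\bv M$ lie in $[0,1]$. Let $N(x)$ be the number of them that are at least $x$. By the Courant--Fischer theorem, $N(x)$ is the largest dimension of a subspace on which $\En(f)\le(1-x)\norm f_\pi^2$. Restricting $\bv W$ and $\pi$ to a vertex set $R$ gives another diffusion, with matrix $\bv M_R$ and counts $N_R(x)$. Its energy agrees with $\En$ on vectors supported in $R$.

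\begin{lemma}[From Laplacians to diffusions]\label{lem:resolvent}
Given $t>0$ and $\xi\in(0,1/2)$, we can compute in time $\tilde O(m+n/\xi^2)$ a matrix $\bv W$ with $\tilde O(n/\xi^2)$ nonzeros such that, with high probability, $(\bv W,\pi)$ is a diffusion and $\norm{\bv M-t(\Lap+t\bv I)^{-1}}_2\le\xi$.
\end{lemma}
\begin{proof}
Attach to each vertex $u$ a new pendant vertex by an edge of weight $t\pi_u$. The Schur complement onto the new vertices is
\[
\bv S=t\bv\Pi-t^2\bv\Pi(\bv L+t\bv\Pi)^{-1}\bv\Pi=t\,\bv\Pi^{1/2}\big(\bv I-t(\Lap+t\bv I)^{-1}\big)\bv\Pi^{1/2}\preceq t\bv\Pi .
\]
Fact \ref{fact:schur} with accuracy $\xi/2$, followed by scaling, gives a sparse Laplacian $\tilde{\bv S}$ with $(1-\xi)\bv S\preceq\tilde{\bv S}\preceq\bv S$. Let $\bv W=\bv\Pi-\tilde{\bv S}/t$. It is positive semidefinite, so its diagonal is nonnegative. Its off-diagonal entries are nonnegative and its row sums are $\pi_u$. The norm bound follows from $0\preceq\bv S-\tilde{\bv S}\preceq\xi t\bv\Pi$.
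\end{proof}

\begin{lemma}[Counting with relative error]\label{lem:count}
Fix constants $x<y$ and $\xi\in(0,1)$. For any diffusion we can compute, in time $\tilde O(\nnz(\bv W)+n)$, an integer $k$ that satisfies $N(y)\le k\le(1+\xi)N(x)$ with high probability.
\end{lemma}
\begin{proof}
Let $q$ be a step from $x$ to $y$ with error $\theta=\xi/(10n)$ and degree $O(\log n)$. Then $q(\bv M)\succeq0$ and $N(y)-n\theta\le\tr q(\bv M)\le N(x)+n\theta$. Fact \ref{fact:conc}(a) gives $T$ with $\tr q(\bv M)\le T\le(1+\xi/2)\tr q(\bv M)$. Return $k=\lfloor T+n\theta\rfloor$. We have $N(y)\le k\le(1+\xi/2)N(x)+0.3\xi$. This is at most $(1+\xi)N(x)$ if $N(x)\ge1$, and forces $k=0$ otherwise.
\end{proof}

\section{Constant Factor Approximation via Cluster Removal}\label{sec:main}

Throughout this section we fix the constants
\[
\rho=10^{-4},\qquad\delta=30\rho,\qquad\eta=\rho^4/40,\qquad c_0=\eta/26 .
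\]
Our goal is to analyze Algorithm \ref{alg:count}. Its subroutine, Algorithm \ref{alg:find}, is given in Section \ref{sec:find}.

\begin{algorithm}[h]
\caption{Eigenvalue counter using cluster removal}\label{alg:count}
\begin{algorithmic}[1]
\STATE \textbf{Input:} A diffusion $(\bv W,\pi)$. Set $R=[n]$ and $r=0$.
\FOR{$O(\log n)$ rounds}
\STATE Use Lemma \ref{lem:count} to compute integers $\hat a,\hat b$ with\\ $N_R(1-\frac\eta2)\le\hat a\le(1+\frac\eta3)N_R(1-\eta)$ and $N_R(\frac1{20})\le\hat b\le(1+\frac\eta3)N_R(\frac1{40})$.
\STATE If $(1+\frac\eta3)\hat a\le\hat b$, \textbf{return} $r+\hat a$.
\STATE Run Algorithm \ref{alg:find} on the restriction to $R$. Delete the returned sets from $R$ and add their number to $r$.
\ENDFOR
\STATE Report failure.
\end{algorithmic}
\end{algorithm}

\subsection{Each Cluster Accounts for One Eigenvalue}

\begin{definition}[Cluster]\label{def:cluster}
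A nonempty set $C$ is a \emph{cluster} if
\begin{enumerate}
\item[(i)] $\En(\one_C)\le\delta\,\pi(C)$, and
\item[(ii)] $\sum_{v\in C}\pi_vf_v^2\le5\cdot\frac12\sum_{u,v\in C}\bv W_{uv}(f_u-f_v)^2$ whenever $\sum_{v\in C}\pi_vf_v=0$.
\end{enumerate}
\end{definition}

Since $\En(\one_C)=\pi(C)-\sum_{u,v\in C}\bv W_{uv}$, both conditions depend only on the restriction to $C$. So a cluster of a restricted diffusion is also a cluster of the original one.

\begin{lemma}[Cluster removal]\label{lem:removal}
Let $C_1,\dots,C_r$ be disjoint clusters, and let $R$ be the set of remaining vertices. Then
\[
N(1-c_0)\le r+N_R(1-\eta/2)\qquad\text{and}\qquad r+N_R(1/40)\le N(1/80).
\]
\end{lemma}
\begin{proof}
Take a subspace of dimension $N(1-c_0)$ on which $\En(f)\le c_0\norm f_\pi^2$. Impose the $r$ constraints $\sum_{v\in C_j}\pi_vf_v=0$. Write a vector $f$ in the resulting subspace as $g+h$, where $g$ is supported on the clusters and $h$ on $R$. Summing condition (ii) over the clusters gives $\norm g_\pi^2\le5\En(f)\le5c_0\norm f_\pi^2$. Hence $\norm h_\pi^2\ge(1-5c_0)\norm f_\pi^2$, and the map $f\mapsto h$ is injective. Moreover
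\[
\En(h)\le2\En(f)+2\En(g)\le12c_0\norm f_\pi^2\le13c_0\norm h_\pi^2=\tfrac\eta2\norm h_\pi^2 .
\]
This proves the first inequality.

For the second, let $g=\sum_j\alpha_j\one_{C_j}$. Using $(\alpha_i-\alpha_j)^2\le2\alpha_i^2+2\alpha_j^2$ in \eqref{eq:energy} gives $\En(g)\le2\sum_j\alpha_j^2\En(\one_{C_j})\le2\delta\norm g_\pi^2$. Let $h$ range over a subspace of dimension $N_R(1/40)$, supported on $R$, on which $\En(h)\le\frac{39}{40}\norm h_\pi^2$. By the triangle and Cauchy--Schwarz inequalities,
\[
\En(g+h)\le\Big(\sqrt{2\delta}\,\norm g_\pi+\sqrt{\tfrac{39}{40}}\,\norm h_\pi\Big)^2\le\big(2\delta+\tfrac{39}{40}\big)\norm{g+h}_\pi^2\le\tfrac{79}{80}\norm{g+h}_\pi^2 .
\]
The vectors $g+h$ form a subspace of dimension $r+N_R(1/40)$.
\end{proof}

\subsection{A Spectral Gap Forces Clusters}\label{sec:structure}

Call a diffusion \emph{gapped} if $a:=N(1-\eta)$ satisfies $a\ge1$ and $N(1/20)\le(1+\eta)a$.

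Let $\zeta=\eta/(4n)$. By Fact \ref{fact:step} there is a polynomial $\phi$ of degree $O(\log n)$ that maps $[0,1]$ to $[0,1]$, with $\phi\le\zeta$ on $[0,\frac1{20}]$ and $\phi\ge1-\zeta$ on $[\frac1{10},1]$. Define
\[
\bv Y=\phi(\bv M)^2,\qquad F_u=\pi_u^{-1/2}\phi(\bv M)\bv e_u,\qquad y_{uv}=\langle F_u,F_v\rangle,\qquad\mu_u=\norm{F_u}_2^2 ,
\]
so that $\bv Y_{uv}=\sqrt{\pi_u\pi_v}\,y_{uv}$. The \emph{mass} of a set $S$ is $\sum_{u\in S}\pi_u\mu_u$. The total mass is $\tr\bv Y$. Comparing eigenvalues shows that
\begin{equation}\label{eq:order}
\bv M\preceq\tfrac1{10}\bv I+\bv Y\qquad\text{and}\qquad\bv I-\bv Y\preceq2(\bv I-\bv M)+2\zeta\bv I .
\end{equation}
Since $\bv Y^2\preceq\bv Y$, we also have the isotropy bound
\begin{equation}\label{eq:iso}
\sum_v\pi_vy_{sv}^2\le\mu_s\qquad\text{for all }s .
\end{equation}

For $\mu_s>0$, define the ball $B(s,\tau)=\{v:\norm{F_v-F_s}_2\le\tau\norm{F_s}_2\}$. For a set $T$, let $\core(T)$ be the largest $C\subseteq T$ in which every $v\in C$ has $\sum_{u\in C}\bv W_{uv}\ge\pi_v/3$. Sets with this property are closed under union. So the core is well defined, is monotone in $T$, and can be computed by repeatedly deleting a violating vertex.

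\begin{lemma}[Small balls]\label{lem:balls}
Let $\mu_s>0$ and $\tau\le50\rho$. Then $\mu_s\pi(B(s,\tau))\le(1-\tau)^{-2}$, and $B(s,\tau)$ has mass at most $2$. If $T\subseteq B(s,\tau)$ and $C=\core(T)$ is nonempty, then $C$ satisfies condition (ii) of Definition \ref{def:cluster}. In particular, $C$ is connected by the edges with $\bv W_{uv}>0$.
\end{lemma}
\begin{proof}
For $v\in B(s,\tau)$ we have $y_{sv}\ge(1-\tau)\mu_s$ and $\mu_v\le(1+\tau)^2\mu_s$. The first two claims then follow from \eqref{eq:iso}.

Let $f$ be supported on $C$ with $\sum_v\pi_vf_v=0$, and let $x=\bv\Pi^{1/2}f$. By Cauchy--Schwarz,
\[
x^T\bv Yx=\Big\|\sum_{v\in C}\pi_vf_v(F_v-F_s)\Big\|_2^2\le\norm f_\pi^2\cdot\tau^2\mu_s\pi(C)\le2\tau^2\norm f_\pi^2 .
\]
The definition of the core and \eqref{eq:order} now give
\[
\frac12\sum_{u,v\in C}\bv W_{uv}(f_u-f_v)^2\ge\frac13\norm f_\pi^2-x^T\bv Mx\ge\Big(\frac13-\frac1{10}-2\tau^2\Big)\norm f_\pi^2\ge\frac15\norm f_\pi^2 .
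\]
If $C$ were disconnected, a nonzero $f$ that is constant on each component would violate this.
\end{proof}

Let $h_s$ be the vector with entries $h_s(v)=y_{sv}$. Define
\[
\Delta_{uv}=\frac{\norm{F_u-F_v}_2^2}{\mu_u+\mu_v},\qquad D_s=\sum_v\pi_vy_{sv}^2\Delta_{sv}+\big(\mu_s-\norm{h_s}_\pi^2\big)+\En(h_s),
\]
where $0/0=0$. All three terms of $D_s$ are nonnegative, the second by \eqref{eq:iso}. Call $s$ \emph{good} if $\mu_s>0$ and $D_s\le\rho^4\mu_s$. The next lemma is the heart of the paper.

\begin{lemma}[Good vertices carry much of the mass]\label{lem:good}
In a gapped diffusion, the good vertices have mass at least $a/2$.
\end{lemma}
\begin{proof}
There are $a$ eigenvalues in $[1-\eta,1]$ and at most $\eta a$ in $[\frac1{20},1-\eta)$. On all others $\phi\le\zeta$. Therefore
\begin{equation}\label{eq:traces}
0.9a\le\tr\bv Y\le2a\qquad\text{and}\qquad\tr\big((\bv I-\bv M)\bv Y\big)\le3\eta a .
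\end{equation}
Define
\[
\bv K_{uv}=\frac{2y_{uv}^2}{\mu_u+\mu_v}=2\int_0^\infty y_{uv}^2\,e^{-z\mu_u}e^{-z\mu_v}\,dz,\qquad\hat{\bv K}=\bv\Pi^{1/2}\bv K\bv\Pi^{1/2}.
\]
By the Schur product theorem, $\bv K\succeq0$. Also $\bv K_{uu}=\mu_u$, so $\tr\hat{\bv K}=\tr\bv Y$. If $\sigma=\mu_u+\mu_v$ is positive, then
\[
\bv K_{uu}+\bv K_{vv}-2\bv K_{uv}=(\sigma-2y_{uv})\Big(1+\frac{2y_{uv}}\sigma\Big)\le2\,(y_{uu}+y_{vv}-2y_{uv}),
\]
and if $\sigma=0$ both ends vanish. By \eqref{eq:energy},
\[
\tr\big((\bv I-\bv M)\hat{\bv K}\big)=\frac12\sum_{u,v}\bv W_{uv}(\bv K_{uu}+\bv K_{vv}-2\bv K_{uv})+\sum_u\ell_u\bv K_{uu}.
\]
The same identity holds with $\bv Y$ and $y_{uv}$ in place of $\hat{\bv K}$ and $\bv K_{uv}$. Since $\bv W_{uv}$ and $\ell_u$ are nonnegative, we get $\tr((\bv I-\bv M)\hat{\bv K})\le2\tr((\bv I-\bv M)\bv Y)\le6\eta a$. Now \eqref{eq:order} and $\hat{\bv K}\succeq0$ give
\[
\tr\big((\bv I-\bv Y)\hat{\bv K}\big)\le12\eta a+4\zeta a\le13\eta a .
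\]
Finally, $y_{sv}^2(1-\Delta_{sv})=y_{sv}\bv K_{sv}$. Thus the first two terms of $D_s$ sum to $\mu_s-\sum_v\pi_vy_{sv}\bv K_{sv}$. The third term is $(\bv Y(\bv I-\bv M)\bv Y)_{ss}/\pi_s$. Hence
\[
\sum_s\pi_sD_s=\tr\big((\bv I-\bv Y)\hat{\bv K}\big)+\tr\big((\bv I-\bv M)\bv Y^2\big)\le16\eta a=0.4\rho^4a .
\]
So the vertices that are not good have mass at most $0.4a$, out of a total of at least $0.9a$.
\end{proof}

\begin{lemma}[Good vertices give clusters]\label{lem:cluster}
Let $s$ be good and $C_s=\core(B(s,\rho))$. Then $\mu_s\pi(C_s)\ge1-9\rho$. For every $T$ with $C_s\subseteq T\subseteq B(s,7\rho)$, the set $\core(T)$ is a cluster.
\end{lemma}
\begin{proof}
Let $B=B(s,\rho)$. For $v\in B$ we have $|y_{sv}-\mu_s|\le\rho\mu_s$. For $v\notin B$, put $z=\norm{F_v-F_s}_2^2>\rho^2\mu_s$. Then $\mu_v\le2\mu_s+2z$, so $\Delta_{sv}\ge z/(3\mu_s+2z)\ge\rho^2/5$. Using Lemma \ref{lem:balls} and the first term of $D_s$,
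\[
\norm{h_s-\mu_s\one_B}_\pi^2\le\rho^2\mu_s^2\pi(B)+5\rho^{-2}D_s\le7\rho^2\mu_s\le(3\rho)^2\mu_s .
\]
The other two terms of $D_s$ give $\norm{h_s}_\pi\ge(1-\rho)\sqrt{\mu_s}$ and $\En(h_s)\le\rho^2\mu_s$. The triangle inequality for $\norm\cdot_\pi$ and for $\sqrt{\En}\le\norm\cdot_\pi$ yields
\[
\mu_s\pi(B)\ge(1-4\rho)^2\qquad\text{and}\qquad\mu_s\En(\one_B)\le16\rho^2 .
\]
Deleting a vertex $v$ from a set $S$ changes $\En(\one_S)$ by $-\pi_v+2\sum_{u\in S}\bv W_{uv}-\bv W_{vv}$. This is below $-\pi_v/3$ for each deletion made while computing a core. Therefore $\En(\one_{C_s})\le\En(\one_B)$ and $\pi(B\setminus C_s)\le3\En(\one_B)$. It follows that $\mu_s\pi(C_s)\ge(1-4\rho)^2-48\rho^2\ge1-9\rho$.

Let $C=\core(T)$, which contains $C_s$. By Lemma \ref{lem:balls}, $C$ satisfies condition (ii), and $\mu_s\pi(C\setminus C_s)\le(1-7\rho)^{-2}-(1-9\rho)\le24\rho$. Adding a vertex $v$ to a set raises the energy of its indicator by at most $\pi_v$. So
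\[
\mu_s\En(\one_C)\le16\rho^2+24\rho\le30\rho(1-9\rho)\le\delta\mu_s\pi(C),
\]
which is condition (i).
\end{proof}

\subsection{Finding Many Clusters}\label{sec:find}

\begin{algorithm}[h]
\caption{Cluster finder using local search}\label{alg:find}
\begin{algorithmic}[1]
\STATE \textbf{Input:} A diffusion $(\bv W,\pi)$.
\STATE Compute $\bv\Pi^{-1/2}\phi(\bv M)\bv G$, where $\bv G$ is the Gaussian matrix of Fact \ref{fact:conc}(b). Call its rows $z_u$.
\STATE Make each vertex $u$ a seed independently with probability $\min(1,\pi_u\norm{z_u}_2^2)$.
\FOR{each seed $u$}
\STATE Search from $u$ along edges with $\bv W_{vw}>0$, entering only vertices $v$ with $\norm{z_v-z_u}_2\le4\rho\norm{z_u}_2$. Let $T$ be the set reached and $C=\core(T)$.
\STATE Accept $C$ if it is nonempty, satisfies $\En(\one_C)\le\delta\pi(C)$, and meets no earlier accepted set.
\ENDFOR
\STATE \textbf{Return:} The accepted sets.
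\end{algorithmic}
\end{algorithm}

\begin{lemma}[One round]\label{lem:round}
Condition on the event of Fact \ref{fact:conc}(b) for the vectors $F_u$. Then Algorithm \ref{alg:find} runs in expected time $\tilde O(\nnz(\bv W)+n)$ and returns disjoint clusters. If the diffusion is gapped, their expected number is at least $a/8$.
\end{lemma}
\begin{proof}
The set of vertices that the search from $u$ is allowed to enter contains $B(u,3\rho)$ and is contained in $B(u,5\rho)$. So every accepted set is a cluster, by Lemma \ref{lem:balls} and line 6. Since $\pi_u\mu_u=\bv Y_{uu}\le1$, the probability that $u$ is a seed lies between $0.81\pi_u\mu_u$ and $1.21\pi_u\mu_u$.

\medskip\noindent\textbf{Running time.} Line 2 uses $O(\log^2n)$ products with $\bv M$. Processing a seed takes $O(\log n)$ time per nonzero in the rows of $T$. If $v$ is reached from $u$, then $v\in B(u,5\rho)$, and so $u\in B(v,6\rho)$. This ball has mass at most $2$. Hence each vertex is reached from at most $3$ seeds in expectation.

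\medskip\noindent\textbf{Number of clusters.} Choose a maximal family of good vertices $s$ whose balls $B(s,20\rho)$ are pairwise disjoint, and call them centers. For every good $u$ there is a center $s$ with $\norm{F_u-F_s}_2\le20\rho(\norm{F_u}_2+\norm{F_s}_2)$, which implies $u\in B(s,50\rho)$. By Lemmas \ref{lem:balls} and \ref{lem:good}, there are at least $a/4$ centers.

Fix a center $s$. By Lemma \ref{lem:cluster}, $C_s$ has mass at least $(1-\rho)^2(1-9\rho)\ge0.99$. So it contains a seed $u$ with probability at least $1-e^{-0.8}>1/2$. Suppose that it does. As $u\in B(s,\rho)$, we have
\[
C_s\subseteq B(s,\rho)\subseteq B(u,3\rho)\qquad\text{and}\qquad B(u,5\rho)\subseteq B(s,7\rho).
\]
Since $C_s$ is connected, the search from $u$ reaches a set $T$ with $C_s\subseteq T\subseteq B(s,7\rho)$. By Lemma \ref{lem:cluster}, $\core(T)$ is a cluster. Either it is accepted, or it meets a set accepted for an earlier seed $u'$.

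In the second case $B(u',5\rho)$ meets $B(s,7\rho)$. Then $\norm{F_{u'}}_2\le\frac{1+7\rho}{1-5\rho}\norm{F_s}_2$, and so $B(u',5\rho)\subseteq B(s,20\rho)$. In both cases some accepted set lies inside $B(s,20\rho)$. These balls are disjoint, which proves the bound.
\end{proof}

\subsection{Main Accuracy Bounds}

\begin{lemma}[Counting across a constant gap]\label{lem:exact}
Algorithm \ref{alg:count} runs in expected time $\tilde O(\nnz(\bv W)+n)$. With high probability it returns an integer $k$ with $N(1-c_0)\le k\le N(c_0)$.
\end{lemma}
\begin{proof}
The estimates in line 3 and the Gaussian embeddings all succeed with high probability. A failure costs at most polynomial time, so Lemmas \ref{lem:count} and \ref{lem:round} give the running time. Assume below that there is no failure.

If the algorithm returns in line 4, then $N_R(1-\eta/2)\le\hat a\le N_R(1/40)$. Lemma \ref{lem:removal} gives $N(1-c_0)\le r+\hat a\le N(1/80)\le N(c_0)$, as required.

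If it does not return, then $\hat a\ge1$. So $a=N_R(1-\eta)\ge1$, and $N_R(1/20)\le\hat b\le(1+\eta/3)^2a\le(1+\eta)a$. That is, the restriction to $R$ is gapped. Let $g(x)=(x-\frac1{20})_+$ and $\Phi(R)=\tr g(\bv M_R)$. In the gapped case, $0.9\le\Phi(R)\le2a$. For a cluster $C$, the top eigenvalue of $\bv M_C$ is at least $1-\delta$, so $\Phi(C)\ge0.9$. By Fact \ref{fact:pinch} and Lemma \ref{lem:round}, the round decreases $\Phi$ by at least $0.9a/8\ge\Phi(R)/20$ in expectation. Initially $\Phi\le n$. By Markov's inequality, the probability of not returning within $j+1$ rounds is at most $n(19/20)^j/0.9$, apart from the failure events above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a scale $t$, apply Lemma \ref{lem:resolvent} with $\xi=c_0/2$ and then Lemma \ref{lem:exact}. By Weyl's inequality, the $i$th largest eigenvalue of $\bv M$ is within $c_0/2$ of $t/(\lambda_i+t)$. So we obtain an integer $k_t$ with
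\[
\#\{i:\lambda_i\le c_0t/2\}\le k_t\le\#\{i:\lambda_i\le2t/c_0\}.
\]
The nonzero eigenvalues lie in a known range $[n^{-O(1)},n^{O(1)}]$. Let $t$ run over $O(\log n)$ consecutive powers of two. Choose the first so that $2t/c_0$ is below this range, and the last so that $c_0t/2$ is above it.

For each $i$, let $t$ be the least scale with $k_t\ge i$. This is the first scale exactly when $\lambda_i=0$, and then we return $0$. Otherwise we return $t$. In that case $k_{t/2}<i\le k_t$, which gives $c_0t/4<\lambda_i\le2t/c_0$. So $\kappa=4/c_0$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cheeger}]
If $\lambda_k=0$, take indicators of connected components. Otherwise let $\kappa''=80/c_0$ and $t=\lambda_k/c_0$, and let $\bv W=t\bv\Pi(\bv L+t\bv\Pi)^{-1}\bv\Pi$. The matrix $\bv L+t\bv\Pi$ is strictly diagonally dominant with nonpositive off-diagonal entries, so its inverse is nonnegative. Thus $(\bv W,\pi)$ is a diffusion with $\bv W\one=\pi$ and $\bv M=t(\Lap+t\bv I)^{-1}$. The gap assumption gives $N(1-c_0)=N(1/80)=k$.

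Take a maximal family $C_1,\dots,C_r$ of disjoint clusters, with remaining set $R$. By Lemma \ref{lem:removal},
\[
k-r\le N_R(1-\eta/2)\le N_R(1-\eta)\le N_R(1/20)\le N_R(1/40)\le k-r .
\]
If $r<k$, the restriction to $R$ is gapped. Lemmas \ref{lem:good} and \ref{lem:cluster} then give another cluster, a contradiction. So $r=k$.

Let $g_j=\bv\Pi^{-1}\bv W\one_{C_j}$ and $\psi_j=(g_j-\frac12)_+$. The $g_j$ are nonnegative and sum to at most $1$ in each coordinate, so the $\psi_j$ have disjoint supports. For $\lambda\ge0$ we have $(\frac\lambda{\lambda+t})^2\le\frac\lambda{\lambda+t}$ and $\lambda(\frac t{\lambda+t})^2\le t\cdot\frac\lambda{\lambda+t}$. Expanding in the eigenbasis of $\Lap$ therefore gives
\[
\norm{g_j-\one_{C_j}}_\pi^2\le\En(\one_{C_j})\le\delta\pi(C_j)\qquad\text{and}\qquad g_j^T\bv Lg_j\le t\,\En(\one_{C_j})\le t\delta\pi(C_j).
\]
The map $x\mapsto(x-\frac12)_+$ is $1$-Lipschitz. Hence $\norm{\psi_j}_\pi\ge(\frac12-\sqrt\delta)\sqrt{\pi(C_j)}$ and $\psi_j^T\bv L\psi_j\le t\delta\pi(C_j)\le t\norm{\psi_j}_\pi^2$. For the normalized Laplacian, Cheeger's sweep finds a subset of the support of $\psi_j$ with conductance at most $\sqrt{2t}$; see \cite{LOT14}.
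\end{proof}

\section{Improved Accuracy via Probing}\label{sec:probing}

This section proves Theorem \ref{thm:eps}. We work with a symmetric matrix $\bv X\in\R^{n\times n}$ satisfying $\norm{|\bv X|}_2\le1$. Here $N(x)$ counts the eigenvalues of $\bv X$ that are at least $x$.

\subsection{Preliminary Lemmas}

Let $r=\lfloor\frac18\log_9n\rfloor$ and $T=\lceil\sqrt n\rceil$. For a random graph $H$ on $[n]$ and a fixed matrix $\bv Z$, define the seminorm
\[
\norm{\bv Z}_H=\Big(\E\sum_{u\ne v,\ uv\notin H}\bv Z_{uv}^2\Big)^{1/2}\le\norm{\bv Z}_F .
\]

\begin{lemma}[Locating the large entries]\label{lem:heavy}
In time $\tilde O(\nnz(\bv X)+n^{3/2})$ we can sample a graph $H$ in which every set of $j$ vertices spans at most $jTr$ edges. It satisfies $\norm{q(\bv X)}_H^2\le n^{3/4}$ for every polynomial $q$ of degree at most $r$ that is bounded by $1$ in magnitude on $[-1,1]$.
\end{lemma}
\begin{proof}
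Let $J=\lceil\log_2n\rceil$ and $w=\sum_{j=0}^J(|\bv X|/2)^j\one$. Every entry of $(|\bv X|/2)^{J+1}\one$ is at most $2^{-J-1}\sqrt n\le1$, so $|\bv X|w\le2w$ entrywise. Thus $\bv P_{uv}=|\bv X_{uv}|w_v/(2w_u)$ has row sums at most $1$. It defines a random walk that may stop, and
\[
(\bv X^j)_{uv}^2\le(|\bv X|^j)_{uv}^2=4^j(\bv P^j)_{uv}(\bv P^j)_{vu}.
\]
From each vertex $u$ run $T$ walks of length $r$, and join $u$ in $H$ to every other vertex visited. Each vertex creates at most $Tr$ edges, which gives the first claim.

For $1\le j\le r$, the pair $uv$ is missing from $H$ with probability at most $(1-(\bv P^j)_{uv})^T$. Since $x(1-x)^T\le1/T$ on $[0,1]$,
\[
\norm{\bv X^j}_H^2\le\frac{4^j}T\sum_{u,v}(\bv P^j)_{vu}\le4^j\sqrt n .
\]
The Bernstein--Walsh inequality gives $|q(z)|\le(2|z|+1)^r=9^r$ on the circle $|z|=4$. By Cauchy's estimate, the coefficients of $q$ satisfy $|q_j|\le9^r4^{-j}$. As $\norm{\bv I}_H=0$, we conclude that $\norm{q(\bv X)}_H\le\sum_{j\ge1}|q_j|2^jn^{1/4}\le9^rn^{1/4}\le n^{3/8}$.
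\end{proof}

\begin{lemma}[Probing]\label{lem:probe}
Let $Q\ge\max(1,4Tr)$ be an integer and let $\bv Z$ be symmetric. With $Q$ products with $\bv Z$ and $\tilde O(\nnz(\bv X)+n^{3/2})$ further time, we can compute $\hat z$ with $\E(\hat z-\tr\bv Z)^2\le\frac4Q\norm{\bv Z}_H^2$.
\end{lemma}
\begin{proof}
Sample $H$. Every subgraph has a vertex of degree at most $2Tr$, so we can order the vertices so that each has at most $2Tr$ earlier neighbors. In this order, give each vertex a uniformly random color in $[Q]$ among those not used by its earlier neighbors. Adjacent vertices get different colors. Any other pair shares a color with probability at most $2/Q$.

Draw independent uniform signs $\sigma_u$. Let $x_j$ be the sum of $\sigma_u\bv e_u$ over the vertices of color $j$, and let $\hat z=\sum_jx_j^T\bv Zx_j$. Then $\hat z-\tr\bv Z$ is the sum of $\sigma_u\sigma_v\bv Z_{uv}$ over ordered pairs $u\ne v$ of equal color. Its second moment over the signs is $2\sum\bv Z_{uv}^2$ over the same pairs. Now average over the coloring and over $H$.
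\end{proof}

\subsection{Main Accuracy Bound}

\begin{lemma}[All eigenvalues of a sparse matrix]\label{lem:sparse}
For an absolute constant $c>0$, all eigenvalues of $\bv X$ can be approximated to $\pm\epsilon$ in time $(\nnz(\bv X)+n)\,n^{1-c\epsilon}\poly(\log n,1/\epsilon)$.
\end{lemma}
\begin{proof}
Fix a threshold $t$. We first find an integer $k$ with $N(t+\epsilon)\le k\le N(t-\epsilon)$.

Let $f$ be the average of two steps, at $t-3\epsilon/4$ and at $t+3\epsilon/4$, each of width $\epsilon/4$ and error $\zeta=1/(100n)$. Its degree is $O(\epsilon^{-1}\log n)$. Let $h=\min(f,1-f)$ and $S=\tr h(\bv X)$. We have $f\le\zeta$ below $t-\epsilon$ and $f\ge1-\zeta$ above $t+\epsilon$. Summing over the eigenvalues gives
\begin{equation}\label{eq:slack}
N(t+\epsilon)+S-2n\zeta\le\tr f(\bv X)\le N(t-\epsilon)-S+2n\zeta .
\end{equation}
So any estimate within $S+0.4$ of $\tr f(\bv X)$ rounds to a valid $k$.

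Let $q$ be a step at $t$ of width $\epsilon/2$ and degree $r$. Its error is $\theta=2e^{-c_1\epsilon r/2}=O(n^{-\Omega(\epsilon)})$. We claim that
\[
(f-q)^2\le3h+\theta^2\qquad\text{on }[-1,1].
\]
If $|x-t|\le\epsilon/2$, then $h(x)\ge1/3$. If $x<t-\epsilon/2$, then $f(x)\le2/3$, so $f(x)\le2h(x)$, and $(f-q)^2\le f^2+q^2\le2h+\theta^2$. The case $x>t+\epsilon/2$ is symmetric. With Lemma \ref{lem:heavy}, the claim gives
\[
\norm{f(\bv X)}_H^2\le2\norm{f(\bv X)-q(\bv X)}_F^2+2\norm{q(\bv X)}_H^2\le6S+2n\theta^2+2n^{3/4}.
\]
Apply Lemma \ref{lem:probe} to $\bv Z=f(\bv X)$ with $Q=\lceil1000(n\theta^2+n^{3/4})\rceil=O(n^{1-c\epsilon})$. The mean squared error is at most $0.024S+0.008\le0.05(S+0.4)^2$. By Chebyshev's inequality and \eqref{eq:slack}, rounding gives a valid $k$ with probability at least $0.95$. The median of $O(\log n)$ trials is valid with high probability.

Compute such counts $k_j$ at the thresholds $t_j=-1+j\epsilon$, for $0\le j\le\lceil2/\epsilon\rceil+2$. Estimate the $i$th largest eigenvalue by the largest $t_j$ with $k_j\ge i$, or by $-1$ if there is none. Then $k_j\ge i>k_{j+1}$ places this eigenvalue in $[t_j-\epsilon,t_j+2\epsilon]$. If there is no such $j$, the eigenvalue is below $-1+\epsilon$. Halving $\epsilon$ completes the proof.
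\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Let $\xi$ be a small constant multiple of $\epsilon$, and use the scales $t$ from the proof of Theorem \ref{thm:main}. The matrix $\bv M$ of Lemma \ref{lem:resolvent} is nonnegative with norm at most $1$, so Lemma \ref{lem:sparse} applies to it. At each scale we get estimates $\tilde\nu_i$ within $2\xi$ of $t/(\lambda_i+t)$.

If $\lambda_i=0$, then $\tilde\nu_i>3/4$ at every scale, and we return $0$. Otherwise a scale in $[\lambda_i,2\lambda_i)$ has $\tilde\nu_i\in[\frac14,\frac34]$. At any scale with this property, $t(1/\tilde\nu_i-1)=(1\pm O(\xi))\lambda_i$, and we return this value.
\end{proof}

\section{Sublinear Time via Random Sampling}\label{sec:sampling}

In both proofs below we query all the degrees or row sums $d_u$, and order the indices by them, breaking ties arbitrarily.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
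Here $\pi_u=d_u$. Draw $s=O(\gamma^{-1}\epsilon^{-2}\log n)$ random neighbors of each vertex $u$. For each sample $v$ that comes after $u$ in the order, add an edge $uv$ of weight $d_u/s$. The Laplacian $\tilde{\bv L}$ of the sampled graph has expectation $\bv L$.

Let $\bv B=\bv L+\gamma\bv\Pi$. After multiplication by $\bv B^{-1/2}$ on both sides, each sample is positive semidefinite with norm at most $\frac{d_u}{s\gamma}(\frac1{d_u}+\frac1{d_v})\le\frac2{s\gamma}$. The expectations sum to a matrix of norm at most $1$. So Fact \ref{fact:conc}(c) applies with $\ell=\sigma^2=2/(s\gamma)$, and gives $-\epsilon\bv B\preceq\tilde{\bv L}-\bv L\preceq\epsilon\bv B$. By Courant--Fischer, the $i$th eigenvalue of $\bv\Pi^{-1/2}\tilde{\bv L}\bv\Pi^{-1/2}$ is within $\epsilon(\lambda_i+\gamma)$ of $\lambda_i$. Parts (a) and (b) follow by applying Theorems \ref{thm:main} and \ref{thm:eps} to the sampled graph, with the original vertex weights, and adjusting $\epsilon$ and $\gamma$ by constant factors.

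If the graph is connected, run (a) with $\gamma=1,\frac12,\frac14,\dots$ until $\tilde\lambda_2\ge2\gamma$. When this happens $\lambda_2\ge\gamma/\kappa'$, and it happens at the latest when $\lambda_2\ge3\kappa'\gamma$. So we learn $\lambda_2$ up to a constant factor in time $\tilde O(n/\lambda_2)$. Run (a) or (b) once more with $\gamma$ a small constant multiple of $\lambda_2$, and return $\tilde\lambda_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
Assume $\bv A\ne0$. Let $d_u=\sum_v|\bv A_{uv}|$ and $t^2=\frac1n\sum_ud_u^2$, so that $t\le\norm{|\bv A|}_2$. Let $s=O(\epsilon^{-2}\log n)$. From each nonzero row $u$ draw $s_u=\lceil s\max(1,d_u^2/t^2)\rceil$ samples. The total number of samples is $O(ns)$. Put $\theta_u=d_u/s_u$, and note that $\theta_u\le\min(d_u,t^2/d_u)/s\le t/s$.

Start from $\bv X=0$. For each sample $v$ from row $u$ that is not after $u$ in the order, add $\mathrm{sign}(\bv A_{uv})\theta_u$ to the entries $(u,v)$ and $(v,u)$, only once if $u=v$. Then $\E\bv X=\bv A$. All contributions to an entry have the same sign, so also $\E|\bv X|=|\bv A|$.

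Each sample has norm at most $t/s$. The sum of the expected squares of the samples is diagonal. Its $v$th entry is $\sum_u|\bv A_{uv}|\theta_{u\vee v}$, where $u\vee v$ is the later of the two indices. As $\theta_{u\vee v}\le t^2/(sd_v)$, this entry is at most $t^2/s$. By Fact \ref{fact:conc}(c), both $\norm{\bv X-\bv A}_2$ and $\norm{|\bv X|-|\bv A|}_2$ are at most $\epsilon t$.

For $J=\lceil\log_2n\rceil$, the number $\hat\mu=\norm{|\bv X|^J\one}_2^{1/J}$ lies between $\norm{|\bv X|}_2$ and $2\norm{|\bv X|}_2$, because $|\bv X|$ has a nonnegative top eigenvector. Apply Lemma \ref{lem:sparse} to $\bv X/\hat\mu$. Weyl's inequality gives total error $O(\epsilon)\norm{|\bv A|}_2$, and we rescale $\epsilon$.
\end{proof}

\section{Conclusion}

Every Laplacian eigenvalue can be approximated to a constant factor in nearly linear time, and to a factor $1\pm\epsilon$ in subquadratic time. On well connected graphs, neither task requires reading all of the edges. The results are theoretical: our constants are far too large for practical use, and we have not run experiments.

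The main open question is how small the factor in Theorem \ref{thm:main} can be made. It would be interesting to find the least gap ratio for which Theorem \ref{thm:cheeger} holds, and to decide whether a factor $1\pm\epsilon$ is possible in time $(m+n^{2-c})\poly(\log n,1/\epsilon)$ with $c>0$ independent of $\epsilon$.

\end{document}
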